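\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\X}{{\mathsf X}}
\newcommand{\Y}{{\mathsf Y}}
\newcommand{\PP}{{\mathfrak P}}
\newcommand{\Vh}{\widehat V}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\arm}{\operatorname{arm}}
\newcommand{\leg}{\operatorname{leg}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Mirror symmetry of the vertex function]{Mirror symmetry of the vertex function of the Hilbert scheme of points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The vertex function of the Hilbert scheme of $n$ points in $\C^2$ is a $q$-hypergeometric series in a K\"ahler parameter, depending on an equivariant parameter. We prove that it is symmetric in the two parameters. This gives the three-dimensional mirror symmetry conjecture for vertex functions of the Hilbert scheme, for all $n$.
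\end{abstract}

\section{Introduction}

The vertex function of a Nakajima quiver variety is the generating series of $K$-theoretic counts of quasimaps, see \cite{O}. It is a $q$-hypergeometric solution of difference equations of two kinds, in the K\"ahler parameters and in the equivariant parameters. The three-dimensional mirror symmetry conjecture of Okounkov and Aganagic, see \cite{AO}, says that dual varieties have the same vertex functions. Here the two kinds of parameters are exchanged, and the transition matrix is given by the elliptic stable envelopes.

The conjecture was proved for hypertoric varieties in \cite{SZ}, for cotangent bundles of full flag varieties in \cite{D}, and for bow varieties of finite type $A$ in \cite{BD}. The basic example of affine type is the Hilbert scheme of $n$ points in $\C^2$, which is expected to be self-dual. For it, the leading term of the conjecture in the equivariant parameter was proved in \cite{DS}. Self-duality of the quantum $K$-theory ring, which is the limit $q\to1$, was obtained in \cite{KZ}. We know of no earlier proof for the vertex function itself.

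In this paper we prove the conjecture for the Hilbert scheme. Let $\Vh_\la(a,z;t)$ be the normalized vertex function at the fixed point labeled by a partition $\la$, see \eqref{Vhat}. Here $z$ is the K\"ahler parameter, and $a$, $t/a$ are the weights of the coordinates on $\C^2$. We show that
$$
\Vh_\la(a,z;t)=\Vh_\la(z,a;q/t)
$$
as power series in $a,z$, see Theorem \ref{main}. In general the double series diverges, and the two sides define different meromorphic functions. We show that these functions are related by the matrix of elliptic stable envelopes, see Theorem \ref{analytic}.

Our method resembles an idea of Mukhin and Varchenko \cite{MV}. They let the numerator and the denominator of the qKZ phase function vary independently. This splits the $R$ matrix into two intertwiners and produces an extended difference system, in which the highest weights are shifted too. We use no theorem of \cite{MV}. In the factor $\prod g(x_s/ax_r)$ of our phase function we let the numerator variables $x_s$ and the denominator variables $x_r$ vary independently. The phase function then splits into two intertwiners, see Lemma \ref{pairs}. They give an extended system of relations which controls the shifts of both $z$ and $a$. The duality of the double affine Hecke algebra exchanges the two intertwiners, so the extended system is mirror symmetric. We prove that it has only one formal solution supported at a given solution of the Bethe equations, and we identify this support on both sides.

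Writing a circular quiver as a trace of operators exchanged by a Fourier transform is familiar in physics, see \cite{GHP}. The relation between mirror symmetry and the duality of Ruijsenaars \cite{R} was found in \cite{GK}. Twisted traces are related to quantum differential equations in \cite{KMP}.

Section \ref{vertex section} defines the vertex function and expands it at $q=1$. Section \ref{algebra section} describes the algebra of difference operators and the two intertwiners. Section \ref{trace section} contains the main results, Theorems \ref{main} and \ref{analytic}.

\section{Vertex function}\label{vertex section}

\subsection{Partitions}
Fix a partition $\la$ of $n$. We identify it with the set of boxes $s=(i,j)$, where $j\geq0$ and $0\leq i<\la_{j+1}$. Set $o=(0,0)$, $\alpha=(1,0)$, $\beta=(0,1)$, $s^\pm=s\pm(1,1)$. The content of $s$ is $c(s)=i-j$, and $c(\la)=\sum_sc(s)$.

Let $\arm(s)$ and $\leg(s)$ be the numbers of boxes of the form $s+k\alpha$ and $s+k\beta$ with $k>0$. Set $h(s)=\arm(s)+\leg(s)+1$. Let $m(s)$ be the number of boxes in $\la_{\geq s}=\la\cap(s+\Z^2_{\geq0})$. For $s\in\la$ we have
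\begin{equation}\label{m}
m(s)=\arm(s)+1+m(s+\beta)=\leg(s)+1+m(s+\alpha)=h(s)+m(s^+).
\end{equation}

A \emph{reverse plane partition} is a function $d:\la\to\Z_{\geq0}$ which weakly increases in the directions $\alpha$ and $\beta$. All sums over $d$ below run over reverse plane partitions. Set $|d|=\sum_sd_s$.

\subsection{The vertex function}
Set $\tau=q/t$ and $\sigma=t/q$. Let $(u)_\infty=\prod_{k\geq0}(1-q^ku)$ and $(u)_k=(u)_\infty/(q^ku)_\infty$ for $k\in\Z$. Set
$$
g(u)=\frac{(qu)_\infty}{(tu)_\infty},\qquad [u]_k=\frac{g(q^ku)}{g(u)}=\frac{(tu)_k}{(qu)_k}.
$$
We have
\begin{equation}\label{flip}
[1/tu]_{-k}=\tau^k[u]_k.
\end{equation}

For $s=(i,j)$ set $\chi_s=a^{c(s)}t^j$. The \emph{vertex function} is
$$
V_\la=\sum_dW(d)\,z^{|d|},\qquad
W(d)=\prod_{s\in\la}[\chi_s]_{d_s}\prod_{s,r\in\la}\frac{[\chi_s/a\chi_r]_{d_s-d_r}}{[\chi_s/\chi_r]_{d_s-d_r}}.
$$
This is the localization formula for the quasimap count, see \cite{O}, \cite{DS}, with a constant absorbed in $z$. Every bracket here is finite and nonzero, also at $a=0$. The \emph{normalized vertex function} is
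\begin{equation}\label{Vhat}
\Vh_\la(a,z;t)=V_\la\prod_{s\in\la}\frac{(\tau w_s)_\infty}{(w_s)_\infty}\in\Q(q,t)[[a,z]],\qquad w_s=a^{h(s)}t^{-\leg(s)}.
\end{equation}

The \emph{mirror substitution} is the involution $a\leftrightarrow z$, $t\leftrightarrow\tau$, with $q$ fixed. We mark its result by the sign $!$. Thus $\Vh^!_\la=\Vh_\la(z,a;\tau)$ and $\sigma^!=1/t$.

\begin{example}
For $n=1$ the $q$-binomial theorem gives $\Vh_\la=(\tau a)_\infty(tz)_\infty/((a)_\infty(z)_\infty)$. For $\la=(2)$ divide $\Vh_\la$ by its restrictions to $a=0$ and to $z=0$. The part of the result linear in $z$ and the part linear in $a$ are
$$
\frac{(1-t)(1-\tau)}{1-q}\,\frac{az}{1-\tau a^2},\qquad
\frac{(1-t)(1-\tau)}{1-q}\,\frac{az}{1-tz^2}.
$$
The mirror substitution exchanges them.
\end{example}

\subsection{The phase function and the Bethe equations}
Let $x=(x_s)$ and $\tilde x=(\tilde x_s)$, $s\in\la$, be variables. Let $T_s$ be the shift $x_s\mapsto qx_s$. Set
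$$
G(x)=\prod_sz^{\log_qx_s}g(x_s),\qquad \Delta(x)=\prod_{s\neq r}g(x_s/x_r)^{-1},\qquad K(x,\tilde x)=\prod_{s,r}g(x_s/a\tilde x_r).
$$
The \emph{phase function} is $\Phi(x)=G(x)\Delta(x)K(x,x)$. The ratio of any of these functions to its shift is rational. We have $W(d)z^{|d|}=\Phi(\chi q^d)/\Phi(\chi)$, where the ratio is taken factor by factor.

Set
\begin{equation}\label{momenta}
p_s(x,\tilde x)=\prod_r\frac{a\tilde x_r-x_s}{a\tilde x_r-tx_s},\qquad
\tilde p_s(x,\tilde x)=\prod_{r\neq s}\frac{\tilde x_s-t\tilde x_r}{t\tilde x_s-\tilde x_r}\;\prod_r\frac{a\tilde x_s-x_r}{a\tilde x_s-tx_r}.
\end{equation}
At $q=1$, the shift $x_s\mapsto x_s/q$ multiplies $K$ by $p_s$, and the shift $\tilde x_s\mapsto q\tilde x_s$ multiplies $\Delta(\tilde x)K$ by $\tilde p_s$. The \emph{Bethe equations} are the equations $T_s\Phi/\Phi=1$ at $q=1$, that is,
\begin{equation}\label{Bethe}
(1-x_s)\,p_s(x,x)=z\,(1-tx_s)\,\tilde p_s(x,x),\qquad s\in\la.
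\end{equation}

\begin{lemma}\label{Hensel}
Let $\mathbb E$ be a field containing $\Q(t,a)$. Equations \eqref{Bethe} have at most one solution of the form
\begin{equation}\label{form}
x_s=\chi_s(1+z^{m(s)}u_s),\qquad u_s\in\mathbb E[[z]]^\times.
\end{equation}
At such a solution no factor in \eqref{momenta}, \eqref{Bethe} vanishes, and the Jacobian of the equations is nonzero.
\end{lemma}
\begin{proof}
The only factors vanishing at $x=\tilde x=\chi$ are $1-x_o$ and those which join a box $r$ to one of the boxes $s=r+\alpha,\ r+\beta,\ r^+$. Since $m(r)>m(s)$, such a factor equals $z^{m(s)}(u_s+O(z))$ times a nonzero constant. By \eqref{m} the powers of $z$ cancel, and the equations become
$$
u_su_{s^+}=C_s\,u_{s+\alpha}u_{s+\beta}+O(z),\qquad C_s\in\mathbb E^\times.
$$
Here $u_r=1$ for $r\notin\la$. At $z=0$ this system is triangular. It has one solution in $(\mathbb E^\times)^n$, and the Jacobian there is nonzero. Apply Hensel's lemma.
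\end{proof}

\subsection{The expansion at $q=1$}
Draw $\la$ as a union of unit squares. An \emph{edge} is a side common to two boxes. For an edge $e$, let $d_e\geq0$ be the difference of the values of $d$ on these boxes. Set
$$
W_0(d)=\frac{\prod_{s:\,s^+\in\la}(d_{s^+}-d_s)!}{d_o!\,\prod_ed_e!},\qquad
\ell(d)=d_o+\sum_ed_e-\sum_{s:\,s^+\in\la}(d_{s^+}-d_s).
$$
Let $\mathcal C$ be the set of nonempty skew diagrams $\la\setminus\mu$ which are connected through edges. We identify them with their indicator functions. Introduce variables $z_s$, $s\in\la$, and set $\mathbf z^d=\prod_sz_s^{d_s}$.

\begin{lemma}\label{flows}
We have $\sum_dW_0(d)\,\eps^{-\ell(d)}\mathbf z^d=\exp\big(\eps^{-1}\sum_{D\in\mathcal C}\mathbf z^D\big)$.
\end{lemma}
\begin{proof}
Call a point common to four boxes a node. Orient the edges in the direction in which $i-j$ grows, and regard $d_e$ as a flow. At the node between $s$ and $s^+$, the incoming and the outgoing flows both equal $d_{s^+}-d_s$.

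Consider an oriented path with both ends on the boundary of $\la$, whose other vertices are nodes. It cuts $\la$ into two parts. The upper part belongs to $\mathcal C$, and every element of $\mathcal C$ other than $\la$ comes from exactly one path. A path has one more edge than nodes, so $\ell(D)=1$ for all $D\in\mathcal C$. The equality $d=\sum k_DD$ means that $k_\la=d_o$ and that the flow is the sum of the paths with multiplicities $k_D$.

Replace each edge $e$ by $d_e$ labeled copies. At each node match the incoming copies with the outgoing ones. There are $\prod(d_{s^+}-d_s)!$ such matchings, and each decomposes the flow into paths. A given decomposition arises $\prod_ed_e!/\prod_{D\neq\la}k_D!$ times. Hence $W_0(d)$ is the sum of $\prod_D1/k_D!$ over all decompositions $d=\sum k_DD$.
\end{proof}

Set $q=e^\eps$, $\mathcal R=\Q(t)[[a]]$, $\vartheta_s=z_s\,\partial/\partial z_s$ and $U=\sum_dW(d)\mathbf z^d$. The next Lemma is close to the results on admissible series in Section 6 of \cite{KS}.

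\begin{lemma}\label{WKB}
The series $S=\eps\log U$ belongs to $\mathcal R[[\eps,\mathbf z]]$. The point $x^*$ with coordinates
$$
x_s^*=\chi_s\exp(\vartheta_sS)\big|_{\eps=0,\ \text{all }z_r=z}
$$
has the form \eqref{form} with $u_s\in\mathcal R[[z]]^\times$.
\end{lemma}
\begin{proof}
Let $u\neq1,1/t$ be a monomial in $a,t$. Taking logarithms and summing powers of consecutive integers, we get
$$
[u]_k=\Big(\frac{1-tu}{1-u}\Big)^ke^{f_u(\eps k,\eps)/\eps}\quad(k\in\Z),\qquad
[1]_k=\frac{(t-1)^k}{\eps^k\,k!}\,e^{f_1(\eps k,\eps)/\eps}\quad(k\geq0).
$$
Here $f_u,f_1$ are power series over $\mathcal R$. They have no terms of degree less than two and vanish at $k=0$. By \eqref{flip}, the case $u=1/t$ reduces to $u=1$. Therefore
$$
W(d)=W_0(d)\,\eps^{-\ell(d)}\kappa^d\,e^{f(\eps d,\eps)/\eps},
$$
where $\kappa_s\in\mathcal R^\times$ and $f$ is a series of the same kind. By Lemma \ref{flows}, $U$ is the value at $\gamma=1$ of
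$$
U_\gamma=e^{\gamma f(\eps\vartheta,\eps)/\eps}\exp\Big(\eps^{-1}\sum_{D\in\mathcal C}\kappa^D\mathbf z^D\Big).
$$

The series $S_\gamma=\eps\log U_\gamma$ satisfies $\partial_\gamma S_\gamma=f(\eps\vartheta+(\vartheta S_\gamma),\eps)\cdot1$. For the coefficient $S_{\gamma,d}$ of $\mathbf z^d$ this says that $\partial_\gamma S_{\gamma,d}-\eps^{-1}f(\eps d,\eps)S_{\gamma,d}$ is a polynomial over $\mathcal R[[\eps]]$ in the coefficients of smaller degree. Neither $\eps^{-1}f(\eps d,\eps)$ nor the initial value at $\gamma=0$ has a pole in $\eps$. By induction on $|d|$, neither has $S_{\gamma,d}$.

Every monomial of $U$ containing $z_s$ is divisible by $\mathbf z^D$ with $D=\la_{\geq s}\in\mathcal C$. So the same holds for $\log U$, and the coefficients of $\mathbf z^D$ in $U$ and $\log U$ agree. They equal $\kappa^D/\eps+O(1)$. This gives the second statement.
\end{proof}

\subsection{The average}
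Set $\K=\Q(t,a,z)$, $\F=\Q(t)((z))$ and $L=\F((a))$. The field $L$ contains $\K$ and $\Q(t)[[a,z]]$. Let $\mathcal O$ be the ring of rational functions of $x,q$ over $\K$ which are regular at $x=x^*$, $q=1$.

Call a functional \emph{local} if it has the form $f\mapsto\sum_{k\geq0}\eps^k(D_kf)(x^*)$, where each $D_k$ is a polynomial over $L$ in the operators $x_s\partial/\partial x_s$. A local functional is defined on $\mathcal O$ and takes values in $L[[\eps]]$. It remains local after composition with a shift or with multiplication by an element of $\mathcal O$. Let $B\in\mathcal O^\times$. If a local functional vanishes on $Bf$ for all Laurent polynomials $f$, then it is zero, as one sees from its first nonzero term.

For a Laurent polynomial $f$ define the \emph{average}
$$
\langle f\rangle=V_\la^{-1}\sum_dW(d)\,z^{|d|}f(\chi q^d).
$$

\begin{lemma}\label{average}
The average is local. For $f\in\mathcal O$ it has the following properties.

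i) $\langle f\rangle=f(x^*)+O(\eps)$.

ii) $\langle\Phi^{-1}T_s(\Phi f)\rangle=\langle f\rangle$. In particular, $x^*$ solves \eqref{Bethe}.

iii) There are nonzero constants $C_1,C_2\in\Q(q,t)$ such that
$$
\Big\langle\prod_sx_s\Big\rangle=C_1\,a^{c(\la)}\frac{\Vh_\la(a,qz;t)}{\Vh_\la(a,z;t)},\qquad
\Big\langle\frac{K(x/q,x)}{K(x,x)}\Big\rangle=C_2\,z^{c(\la)}\frac{\Vh_\la(qa,z;t)}{\Vh_\la(a,z;t)}.
$$
\end{lemma}
\begin{proof}
For $\nu\in\Z^\la$, the average of $x^\nu$ is the value at $z_r=z$ of
$$
\chi^\nu\,\frac{U(q^\nu\mathbf z)}{U(\mathbf z)}=\chi^\nu\exp\sum_{k\geq1}\frac{\eps^{k-1}}{k!}\Big(\sum_s\nu_s\vartheta_s\Big)^kS.
$$
By Lemma \ref{WKB}, it equals $(x^*)^\nu(1+\sum_{k\geq1}\eps^kD_k(\nu))$ with polynomials $D_k$. This proves locality and i). The first formula in iii) is clear.

In the remaining statements we may ignore the boundary of the cone of reverse plane partitions. Indeed, let $B$ be a high power of the product of all factors $1-q^kx_s$, $1-q^ktx_s$ and $x_s-q^kux_r$, where $s\neq r$, $u\in\{1,t,a,t/a\}$, $|k|\leq N$, and $N$ is large. Then $B\in\mathcal O^\times$. So an identity of local functionals needs to be checked only on Laurent polynomials $f$ divisible by $B$. For such $f$ all denominators below cancel, and the terms near the boundary vanish.

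Statement ii) is now the change of the summation variable $d_s\mapsto d_s+1$.

To prove the last formula, let $w$ run over the monomials of
$$
\Theta=\sum_s\chi_s+(a^{-1}-1)\sum_{s,r}\chi_s/\chi_r,
$$
and let $\deg w$ be the degree in $a$. Set $C(a)=\prod_w[w]_{\deg w}^{\pm1}$, where the exponent is the sign of $w$ in $\Theta$. Set $\rho(x)=K(x/q,x)/K(x,x)$. The substitution $a\mapsto qa$ sends $\chi_s$ to $q^{c(s)}\chi_s$. Comparing factor by factor, we get
$$
W(d+c)\,\rho(\chi q^{d+c})=C(a)\;W(d)|_{a\mapsto qa}.
$$
Hence $V_\la(a)\langle\rho f\rangle=z^{c(\la)}C(a)V_\la(qa)\langle f\rangle'$, where $\langle\ \rangle'$ is the average with $qa$ in place of $a$. By Taylor's formula $\langle\ \rangle'$ is local too. So we may put $f=1$.

It remains to find $C(a)$. Let a bar denote the inversion of $a$ and $t$. The formula for the tangent character of the Hilbert scheme, see Chapter 5 of \cite{N}, reads
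$$
\Theta+t^{-1}\bar\Theta=\sum_s(w_s/t+1/w_s).
$$
By \eqref{flip}, $C(a)$ is a power of $\tau$ times $\prod_s[w_s/t]_{h(s)}$. The product in \eqref{Vhat} equals $\prod_sg(w_s/t)$, so $a\mapsto qa$ multiplies it by $\prod_s[w_s/t]_{h(s)}$.
\end{proof}

The mirror objects are first expanded at $q=1$ with $\tau$ fixed. We then substitute $\tau=e^\eps/t$. The mirror average becomes a local functional with values in the same ring $L[[\eps]]$. It is supported at the point $x^{*!}$ obtained from $x^*$ by $a\leftrightarrow z$, $t\mapsto1/t$.

\section{Algebra of difference operators}\label{algebra section}

\subsection{The Macdonald operators}
In this Section we number the variables by $1,\dots,n$. Let $X_k$ be the $k$-th elementary symmetric polynomial in $x$. Set $T_I=\prod_{i\in I}T_i$ and
$$
Y_k=\sigma^{k(k+1)/2}\sum_{|I|=k}\;\prod_{i\in I,\,j\notin I}\frac{\sigma x_i-x_j}{x_i-x_j}\;T_I^{-1}.
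$$

Let $P_\mu(x)$, $\mu_1\geq\dots\geq\mu_n$, be the Macdonald Laurent polynomials with parameters $q,\tau$. We recall some facts from Sections VI.4, VI.6 and VI.9 of \cite{M}. The eigenvalue of $Y_k$ on $P_\mu$ is the $k$-th elementary symmetric polynomial in
$$
y_i(\mu)=q^{-\mu_i}\sigma^{n+1-i},\qquad i=1,\dots,n.
$$
We have the Pieri rule $X_1P_\mu=\sum_i\psi_i(\mu)P_{\mu+e_i}$. The polynomials $P_\mu$ are orthogonal on the torus with the weight $\prod_{i\neq j}(x_i/x_j)_\infty/(\tau x_i/x_j)_\infty$. Let $P^*_\mu(x)$ be $P_\mu(1/x)$ divided by its squared norm. The Cauchy identity and the norm formula give
\begin{equation}\label{Cauchy}
K(x,\tilde x)=\sum_\mu Q_\mu P_\mu(x)P_\mu^*(\tilde x),\qquad
Q_\mu=\text{const}\cdot(t/a)^{|\mu|}\prod_{i=1}^n\frac{(q^{\mu_i+1}\tau^{n-i})_\infty}{(q^{\mu_i}\tau^{n-i+1})_\infty}.
\end{equation}
Note that $Q_\mu=0$ for $\mu_n<0$.

For a difference operator $B=\sum b_\nu(x)T^\nu$ set $B^\vee=\sum\Delta^{-1}\circ T^{-\nu}\circ b_\nu\Delta$. We have
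\begin{equation}\label{Delta}
\frac{T_I\Delta}{\Delta}=\prod_{i\in I,\,j\notin I}\frac{(qx_i-x_j)(x_i-\sigma x_j)}{(x_i-x_j)(tx_i-x_j)}.
\end{equation}
It follows that $Y_k^\vee$ is the operator $Y_k$ written in the variables $1/x_i$.

\subsection{The mirror map}
Let $R$ be the localization of $\K[q]$ at $q=1$. Consider the $\K(q)$-algebra of difference operators generated by all $X_k,Y_k$ and by $X_n^{-1},Y_n^{-1}$. Let $H$ be the $R$-subalgebra of operators whose coefficients have no pole along $q=1$. These coefficients are Laurent polynomials over $R$ divided by products of factors $x_i-q^kx_j$.

We use two standard properties of the spherical double affine Hecke algebra of $GL_n$ over $R$, with parameters $q^{-1},\sigma$, see \cite{C}.
\begin{itemize}
\item It is realized by difference operators without poles along $q=1$, which include the generators above. The realization remains injective modulo $q-1$.
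\item It has an $R$-linear anti-involution exchanging $X_k$ and $Y_k$ for all $k$.
\end{itemize}

\begin{lemma}\label{Sigma}
There is an $R$-linear anti-isomorphism $\Sigma:H\to H^!$ such that $\Sigma X_k=Y_k^!$ and $\Sigma Y_k=X_k$. Its inverse is $\Sigma^!$.
\end{lemma}
\begin{proof}
By the first property, $H$ is the intersection of our $\K(q)$-algebra with the spherical algebra. Hence the anti-involution preserves $H$. By \eqref{Delta}, conjugation by $\Delta/\prod_{i<j}(x_i-x_j)$ sends $Y_k$ to $(t\sigma^n)^kY_k^!$. It fixes $X_k$ and does not change the order of a pole along $q=1$. Rescaling all $T_i$, we get an isomorphism $H\to H^!$ with $X_k\mapsto X_k$, $Y_k\mapsto Y_k^!$. Compose it with the anti-involution.
\end{proof}

For a polynomial $f$ in one variable $u$, set
$$
E(f)=\sigma\sum_if(x_i)\prod_{j\neq i}\frac{\sigma x_i-x_j}{x_i-x_j}\;T_i^{-1}.
$$
Let $\pi_k(X)$ and $\pi_k(Y)$ be the power sums expressed through $X_1,\dots,X_n$ and $Y_1,\dots,Y_n$. Then $E(1)=Y_1$ and $(1-q^{-k})E(u^k)=[\pi_k(X),Y_1]$, so $E(f)\in H$. Set $F(f)=\Sigma^{-1}E^!(f)$. Then
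\begin{equation}\label{F}
F(1)=X_1,\qquad(1-q^{-k})F(u^k)=[X_1,\pi_k(Y)].
\end{equation}

\subsection{The two intertwiners}
We call
$$
(X_k,X_k),\qquad\big(E((1-u)f),\;zE((1-\sigma u)f)\big)
$$
the \emph{$G$-pairs}, and
$$
(Y_k,Y_k),\qquad\big(F((1-u)f),\;aF((1-u/t)f)\big)
$$
the \emph{$K$-pairs}. The map $\Sigma$ sends $G$-pairs to mirror $K$-pairs, and $K$-pairs to mirror $G$-pairs.

\begin{lemma}\label{pairs}
For a $G$-pair $(A,B)$ we have $G\circ A=B\circ G$. For a $K$-pair $(A,B)$ we have $A_xK(x,\tilde x)=B^\vee_{\tilde x}K(x,\tilde x)$.
\end{lemma}
\begin{proof}
The first statement holds because $T_i^{-1}G/G=(1-x_i)/(z(1-\sigma x_i))$.

For $B\in H$ write $BP_\mu=\sum_\nu B_{\nu\mu}P_\nu$. Then $B^\vee P_\nu^*=\sum_\mu B_{\nu\mu}P^*_\mu$, since this is true for the generators. By \eqref{Cauchy}, we need $A_{\nu\mu}Q_\mu=Q_\nu B_{\nu\mu}$. This is clear for the pairs $(Y_k,Y_k)$. By \eqref{F},
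$$
F(f)P_\mu=\sum_if(y_i(\mu))\,\psi_i(\mu)\,P_{\mu+e_i}.
$$
So for the other pairs we need $(1-y_i(\mu))\,Q_\mu=a\,(1-y_i(\mu)/t)\,Q_{\mu+e_i}$. This follows from the formula for $Q_\mu$.
\end{proof}

\subsection{The Lax matrix}
The \emph{symbol} $\bar A(x,p)$ of $A\in H$ is obtained by setting $q=1$ and $T_i^{-1}=p_i$. The symbols form the commutative ring $\bar H=H/(q-1)H$. We consider points $(x,p)$ with nonzero coordinates. Call $x$ \emph{regular} if $x_i\neq x_j$ and $x_i\neq tx_j$ for all $i\neq j$. For regular $x$ introduce the matrices
$$
\X=\operatorname{diag}(x_i),\qquad
\Y_{ij}=t\,p_i\,\frac{(t-1)x_i}{tx_i-x_j}\prod_{k\neq i}\frac{tx_i-x_k}{x_i-x_k}.
$$
By the Cauchy determinant formula, $\bar Y_k$ is the sum of the principal minors of $\Y$ of size $k$. The symbol of $[X_1,A]/(q-1)$ is $\sum_ix_ip_i\,\partial\bar A/\partial p_i$. Hence \eqref{F} gives
\begin{equation}\label{symbols}
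\overline{E(f)}=\tr f(\X)\Y,\qquad \overline{F(f)}=\tr\X f(\Y).
\end{equation}

Suppose that the eigenvalues $y_b$ of $\Y$ are distinct. Denote by $\xi_b$ the diagonal entries of $\X$ in an eigenbasis of $\Y$.

\begin{lemma}\label{chart}
The points $(x,p)$ with regular $x$, taken up to permutations, form an open subscheme of $\operatorname{Spec}\bar H$. If $y$ is also regular, then $\Sigma$ sends $(x,p)$ to the point $(y,p')$, where
$$
p'_b=t\,\xi_b\prod_{r\neq b}\frac{y_b-y_r}{y_b/t-y_r}.
$$
\end{lemma}
\begin{proof}
Invert $\prod_{i\neq j}(x_i-x_j)(tx_i-x_j)$ in $\bar H$. The entries $\Y_{ii}$, and so the $p_i$, are found from the sums $\sum_ix_i^k\Y_{ii}$ by Lagrange interpolation. Thus we obtain the ring of all symmetric regular functions of $(x,p)$ with regular $x$.

At the image of $(x,p)$ the functions $X_k$ are the elementary symmetric polynomials in $y$. So the image lies in the mirror open set and has the form $(y,p')$. By \eqref{symbols}, its Lax matrix satisfies $\Y^!_{bb}=\xi_b$.
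\end{proof}

Let $\theta$ be $t$ or $1/t$. Set $N_\theta(u,v)=\det\big(v-\Y-u\,(v-\theta\Y)\X\big)$.

\begin{lemma}\label{det}
If the $y_b$ are distinct, then for all $b,u,u'$ we have
\begin{gather}
N_\theta(u,y_b)\prod_{r\neq b}(\theta y_b-y_r)=u\,\xi_b\,N_\theta(u,\theta y_b)\prod_{r\neq b}(y_b-y_r),\label{N1}\\
u'N_\theta(u,y_b)\,N_\theta(u',\theta y_b)=u\,N_\theta(u',y_b)\,N_\theta(u,\theta y_b).\label{N2}
\end{gather}
\end{lemma}
\begin{proof}
For generic $(x,p)$ the spectrum $y$ is regular, as one sees by taking $p_1\gg\dots\gg p_n$. By continuity we may assume that $y$ is regular. Then \eqref{N2} follows from \eqref{N1}.

The matrix $t\X\Y-\Y\X$ has rank one. So in an eigenbasis of $\Y$ the matrix $\X$ is a Cauchy matrix with rescaled rows and columns. For either value of $\theta$, its principal minors are
$$
\X_I=\theta^{|I|(|I|-1)/2}\prod_{b\in I}\xi_b\prod_{b,r\in I,\ b\neq r}\frac{y_b-y_r}{\theta y_b-y_r}.
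$$
We have
$$
N_\theta(u,v)=\sum_I(-u)^{|I|}\,\X_I\prod_{r\in I}(v-\theta y_r)\prod_{r\notin I}(v-y_r).
$$
At $v=y_b$ only the sets containing $b$ contribute, and at $v=\theta y_b$ only the other sets do. For $b\notin I$, the term $I\cup\{b\}$ on the left of \eqref{N1} equals the term $I$ on the right.
\end{proof}

\section{The trace and its properties}\label{trace section}

\subsection{The extended system}
For $A,B\in H$ define the \emph{trace}
$$
\Psi(A,B)=\Big\langle\frac{k(x,x)}{K(x,x)}\Big\rangle\in L[[\eps]],\qquad k(x,\tilde x)=A_xB^\vee_{\tilde x}K(x,\tilde x).
$$
We regard $\Psi$ as a functional on the algebra $\mathcal H=H\otimes_RH^{\rm op}\otimes_\K L$. Consider two points of $\operatorname{Spec}\bar H$,
$$
Z=(x^*,p(x^*,x^*)),\qquad\tilde Z=(x^*,\tilde p(x^*,x^*)).
$$
Let $\mathfrak M\subset\mathcal H$ be the kernel of the homomorphism $A\otimes B\mapsto\bar A(Z)\bar B(\tilde Z)$.

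\begin{lemma}\label{trace}
i) For any $K$-pair $(A_1,B_1)$ and any $G$-pair $(A_2,B_2)$,
\begin{equation}\label{extended}
\Psi(AA_1,B)=\Psi(A,B_1B),\qquad\Psi(A_2A,B)=\Psi(A,BB_2).
\end{equation}

ii) We have $\Psi(1,1)=1$ and $\Psi(A,B)=\bar A(Z)\bar B(\tilde Z)+O(\eps)$.

iii) For every $j$ there is $N$ such that $\Psi(\mathfrak M^N)\subset\eps^jL[[\eps]]$.
\end{lemma}
\begin{proof}
The first relation follows from Lemma \ref{pairs}. For the second, write $A_2=\sum b_\nu T^\nu$, so that $B_2=GA_2G^{-1}$. Multiplied by $\Phi$, the two functions to be averaged are
$$
\sum_\nu(b_\nu G\Delta)(x)\,k(q^\nu x,x),\qquad\sum_\nu(b_\nu G\Delta)(q^{-\nu}x)\,k(x,q^{-\nu}x).
$$
Their terms differ by shifts. Apply Lemma \ref{average} ii).

The algebra $\mathcal H$ acts on $L[[x-x^*,\tilde x-x^*,\eps]]\,K$. Give $x_s-x^*_s$ and $\tilde x_s-x^*_s$ degree one, and give $\eps$ degree two. Then $A\otimes B$ acts as the scalar $\bar A(Z)\bar B(\tilde Z)$ plus an operator raising the degree. A local functional vanishes modulo $\eps^j$ on series of sufficiently high order. This proves ii) and iii).
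\end{proof}

We call \eqref{extended} the \emph{extended system}.

\subsection{The spectrum of the Lax matrix}
Let $\Y$ and $\tilde\Y$ be the Lax matrices at $Z$ and $\tilde Z$. The Bethe equations say that
\begin{equation}\label{YY}
(1-\X)\,\Y=z\,(1-t\X)\,\tilde\Y.
\end{equation}
By Lemma \ref{trace}, $\bar A_1(Z)=\bar B_1(\tilde Z)$ for all $K$-pairs. In particular, $\Y$ and $\tilde\Y$ have the same eigenvalues.

Divide the rows and the columns of these matrices into blocks. Block number $k$ consists of the boxes of content $k$. Let $n_k$ be its size.

\begin{lemma}\label{spectrum}
The entries of $\Y$ and $\tilde\Y$ lie in $\F[[a]]$. At $a=0$ both matrices are block triangular. Their eigenvalues at $a=0$ are the elements $z^{c(b)}t^{-j}$, $b=(i,j)\in\la$. The eigenvalue labeled by $b$ occurs in block $k(b)$ of $\Y$ and in block $\tilde k(b)$ of $\tilde\Y$, where
$$
k(b)=\begin{cases}\arm(b)+1,&c(b)>0,\\-\leg(b),&c(b)\leq0,\end{cases}\qquad
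\tilde k(b)=\begin{cases}\arm(b),&c(b)\geq0,\\-\leg(b)-1,&c(b)<0.\end{cases}
$$
\end{lemma}
\begin{proof}
Let $\bar x_s$ be the value of $a^{-c(s)}x_s^*$ at $a=0$. By Lemma \ref{WKB}, none of the differences below vanishes. The factor $(t-1)x_s/(tx_s-x_r)$ is regular at $a=0$, and it vanishes there if $c(s)>c(r)$. For $c(s)=k$, the diagonal entries at $a=0$ are
\begin{align*}
\Y_{ss}&=t^{1-n_k}\prod_{c(r)=k,\ r\neq s}\frac{t\bar x_s-\bar x_r}{\bar x_s-\bar x_r}\;\prod_{c(r)=k-1}\frac{\bar x_r-\bar x_s}{\bar x_r-t\bar x_s},\\
\tilde\Y_{ss}&=t^{1-n_k}\prod_{c(r)=k,\ r\neq s}\frac{\bar x_s-t\bar x_r}{\bar x_s-\bar x_r}\;\prod_{c(r)=k+1}\frac{\bar x_s-\bar x_r}{\bar x_s-t\bar x_r}.
\end{align*}
This proves the first two statements. Let $S_k$ and $\tilde S_k$ be the spectra of the diagonal blocks at $a=0$. By \eqref{YY},
$$
S_k=z\tilde S_k\quad(k>0),\qquad S_k=zt\,\tilde S_k\quad(k<0).
$$

Take the Cauchy identity for $\prod g(x_s/\tilde x_r)$ with $n_k$ variables $x_s$ and $n_{k-1}$ variables $\tilde x_r$. Apply to it the operator $\sum_l(-u\sigma^{-n_k})^lY_l$ in the variables $x$. Apply also the operator $\sum_l(-u\sigma^{-n_{k-1}})^lY_l$ in the variables $1/\tilde x$. The eigenvalues are $\prod_i(1-uq^{-\mu_i}\sigma^{1-i})$, with $i\leq n_k$ and $i\leq n_{k-1}$ respectively. Only partitions $\mu$ with at most $\min(n_k,n_{k-1})$ parts occur. Divide by the kernel and set $q=1$. We get the characteristic polynomials of block $k$ of $\Y$ and of block $k-1$ of $\tilde\Y$.

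Therefore $S_k=\tilde S_{k-1}$ if $n_k=n_{k-1}$. Otherwise the sizes differ by one, and the larger spectrum consists of the smaller one and of $t^{-\min(n_k,n_{k-1})}$. Induction from the two extreme diagonals gives
$$
\tilde S_k=\{z^{\arm(s)}t^{-j}\}\quad(k\geq0),\qquad S_k=\{(zt)^{-\leg(s)}t^{-i}\}\quad(k\leq0),
$$
where $s=(i,j)$ runs over the boxes of content $k$.

To pass from $s$ to $b$ for $\Y$, reverse the order of the boxes with $c>0$ in each row and of the boxes with $c\leq0$ in each column. For $\tilde\Y$ do the same with $c\geq0$ and $c<0$.
\end{proof}

The eigenvalues at $a=0$ are distinct. Hence the eigenvalues of $\Y$ and $\tilde\Y$ have the form
$$
y_b=z^{c(b)}t^{-j}(1+\delta_b),\qquad\delta_b\in a\F[[a]],\qquad b=(i,j)\in\la.
$$
Let $\xi_b,N_\theta$ refer to $Z$, and let $\tilde\xi_b,\tilde N_\theta$ refer to $\tilde Z$. By \eqref{symbols}, the remaining $K$-pairs give
\begin{equation}\label{xi}
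(1-y_b)\,\xi_b=a\,(1-y_b/t)\,\tilde\xi_b.
\end{equation}
By \eqref{YY}, we also have
\begin{equation}\label{special}
\begin{aligned}
N_{1/t}(t,v)&=\det(1-t\X)\prod_r(v-zy_r),\\
\tilde N_t(1,v)&=\det(1-\X)\prod_r(v-y_r/z).
\end{aligned}
\end{equation}

\subsection{Mirror symmetry of the Bethe roots}

\begin{lemma}\label{roots}
We have $y=x^{*!}$. The map $\Sigma$ sends $Z$ to $Z^!$ and $\tilde Z$ to $\tilde Z^!$.
\end{lemma}
\begin{proof}
Write $f\sim f'$ if $f$ is $f'$ times a unit of $\F[[a]]$. The main point is to prove $\delta_b\sim a^{m(b)}$. Until this is done we do not know that $y$ is regular.

Fix $b$. The function $k$ is strictly monotone along the diagonal through $b$. Take $\theta=1/t$ if $k$ is given there by arms, so that it decreases. Take $\theta=t$ if it is given by legs, so that it increases. Let $u'=u_0a^{-k(b)}$ with generic $u_0\in\F$. We claim that
\begin{equation}\label{unit}
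N_\theta(u',y_b)\sim N_\theta(u',\theta y_b)\neq0.
\end{equation}
Indeed, for each $s$ with $c(s)<k(b)$ divide column $s$ of the determinant by $-u'x^*_s$. At $a=0$ the matrix becomes block triangular. Its determinant is the value at $a=0$ of
$$
\prod_{k(r)<k(b)}(v-\theta y_r)\;\prod_{k(r)>k(b)}(v-y_r)\;\cdot M(u_0,v),
$$
where $M$ is the determinant of block $k(b)$. By the choice of $\theta$, the two products do not vanish at $v=y_b$ or at $v=\theta y_b$. The constant and the leading coefficients of $M$ in $u_0$ are proportional to $\prod(v-y_r)$ and $\prod(v-\theta y_r)$, with products over $k(r)=k(b)$. The boxes $b^\pm$ are not among these $r$. So the first coefficient is nonzero at $v=\theta y_b$, and the second is nonzero at $v=y_b$. This proves \eqref{unit}. The same argument applies to $\tilde N_\theta$ and $\tilde k$.

In the next three formulas $\delta_{o^-}=0$. A difference on the right which involves a box outside $\la$ is replaced by $1$.

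Let $c(b)=0$. By \eqref{N1} and \eqref{unit},
$$
\xi_b\sim a^{-\leg(b)}\prod_{r\neq b}(ty_b-y_r),\qquad\tilde\xi_b\sim a^{\arm(b)}\prod_{r\neq b}(y_b/t-y_r).
$$
So \eqref{xi} gives
\begin{equation}\label{d0}
\delta_b-\delta_{b^-}\sim a^{h(b)}(\delta_{b^+}-\delta_b).
\end{equation}
Let $c(b)>0$. Apply \eqref{N2} to $N_{1/t}$ with $u=t$. By \eqref{special} and \eqref{unit},
\begin{equation}\label{d+}
\delta_b-\delta_{b-\alpha}\sim a^{\arm(b)+1}(\delta_{b+\beta}-\delta_b).
\end{equation}
Let $c(b)<0$. Apply \eqref{N2} to $\tilde N_t$ with $u=1$. We get
\begin{equation}\label{d-}
\delta_b-\delta_{b-\beta}\sim a^{\leg(b)+1}(\delta_{b+\alpha}-\delta_b).
\end{equation}

Move along the main diagonal from its last box. Formulas \eqref{d0} and \eqref{m} give $\delta_b-\delta_{b^-}\sim a^{m(b)}$, and hence $\delta_b\sim a^{m(b)}$, for $c(b)=0$. Formulas \eqref{d+}, \eqref{d-} express $\delta_b$ through the values on the diagonal one step closer to the main one. We have $m(b-\alpha)>m(b)$ in the first case and $m(b-\beta)>m(b)$ in the second. By \eqref{m} and induction on $|c(b)|$, we get $\delta_b\sim a^{m(b)}$ for all $b$.

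Thus $y$ has the mirror form \eqref{form}, and in particular it is regular. By Lemma \ref{chart}, the images of $Z$ and $\tilde Z$ are some points $(y,p')$ and $(y,\tilde p')$. From \eqref{N1} and \eqref{special} we find
$$
p'_b=\prod_r\frac{zy_r-y_b}{zy_r-y_b/t},\qquad
\tilde p'_b=\prod_{r\neq b}\frac{y_b-y_r/t}{y_b/t-y_r}\;\prod_r\frac{zy_b-y_r}{zy_b-y_r/t}.
$$
These are the mirror functions \eqref{momenta} at $(y,y)$. So \eqref{xi} is the mirror system \eqref{Bethe}. The mirror Lemma \ref{Hensel} with $\mathbb E=\F$ gives $y=x^{*!}$.
\end{proof}

\subsection{Mirror symmetry of the vertex function}

\begin{thm}\label{main}
Let $\la$ be any partition. Then $\Psi(A,B)=\Psi^!(\Sigma A,\Sigma B)$ for all $A,B\in H$. Moreover,
$$
\Vh_\la(a,z;t)=\Vh_\la(z,a;q/t)\qquad\text{in }\ \Q(q,t)[[a,z]].
$$
\end{thm}
\begin{proof}
Let $\mathfrak m$ be the maximal ideal of the point $(Z,\tilde Z)$ in the commutative ring $\bar{\mathcal H}=\mathcal H/(q-1)\mathcal H$. Let $J_G$ and $J_K$ be the ideals generated by the elements $\bar A\otimes1-1\otimes\bar B$ for the $G$-pairs and for the $K$-pairs. We first show that
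\begin{equation}\label{transverse}
J_G+J_K+\mathfrak m^N=\mathfrak m\qquad\text{for all }N\geq1.
\end{equation}

By Lemma \ref{chart}, $x,p,\tilde x,\tilde p$ are local coordinates at $(Z,\tilde Z)$. Near this point, $J_G$ defines the smooth $2n$-dimensional subscheme
$$
x_s=\tilde x_s,\qquad(1-x_s)\,p_s=z\,(1-tx_s)\,\tilde p_s.
$$
The map $\Sigma$ sends $J_K$ to $J_G^!$, and by Lemma \ref{roots} it sends $\mathfrak m$ to $\mathfrak m^!$. So $J_K$ also defines a smooth $2n$-dimensional subscheme near $(Z,\tilde Z)$. By Lemma \ref{pairs} at $q=1$, this subscheme contains the graph of the functions \eqref{momenta}. Hence it coincides with the graph. The intersection of the two subschemes is therefore given by the Bethe equations. By Lemma \ref{Hensel}, it is a reduced point. This proves \eqref{transverse}.

Set $\Omega(A,B)=\Psi(A,B)-\Psi^!(\Sigma A,\Sigma B)$. The map $\Sigma$ reverses products and exchanges the two kinds of pairs, so $\Omega$ satisfies the extended system. It sends $\mathfrak M$ to $\mathfrak M^!$, so $\Omega$ has property iii) of Lemma \ref{trace}. Also $\Omega(1,1)=0$.

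Suppose that $\Omega\neq0$, and let $\eps^j$ be the lowest power occurring in its values. The coefficient of $\eps^j$ is a nonzero linear functional on $\bar{\mathcal H}$. It vanishes on $J_G$, on $J_K$, on some power of $\mathfrak m$, and on $1$. This contradicts \eqref{transverse}. Thus $\Omega=0$.

Now take $A=Y_n$ and $B=1$. Then $\Psi(Y_n,1)$ is a constant times $\langle K(x/q,x)/K(x,x)\rangle$, and $\Psi^!(X_n,1)$ is the mirror average of $\prod_sx_s$. By Lemma \ref{average} iii), the substitution $a\mapsto qa$ multiplies the series $\Vh_\la/\Vh^!_\la$ by a constant. This series has constant term $1$. So the constant is $1$, and the series does not depend on $a$. The mirror substitution inverts the series, so it does not depend on $z$ either. Hence it equals $1$.
\end{proof}

\subsection{Singularities of vertex functions}
Let $0<|q|<1$, and let $t\in\C^\times$ be generic. The series $\Vh_\la$ converges for small $z$, but its poles in $a$ may accumulate at $a=0$. Similarly, $\Vh^!_\la$ converges for small $a$, and its poles in $z$ may accumulate at $z=0$.

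Let $\PP=(\PP_{\la\mu}(a,z))$, $|\la|=|\mu|=n$, be the pole subtraction matrix of \cite{AO} for the chamber $a\to0$, written in the normalization \eqref{Vhat}. It is the matrix of restrictions of the elliptic stable envelopes to the fixed points, normalized to have ones on the diagonal, up to a rescaling of $z$ and conjugation by a diagonal matrix of monomials. We need the following properties of this meromorphic matrix. The first two are the support and quasi-periodicity properties of stable envelopes. The third is the pole subtraction theorem, see Section 6 of \cite{AO}.
\begin{itemize}
\item[(a)] $\PP_{\la\la}=1$. For $\mu\neq\la$ we have $\PP_{\la\mu}=0$ unless $c(\mu)>c(\la)$.
\item[(b)] $\PP_{\la\mu}(qa,z)=C_{\la\mu}\,z^{c(\mu)-c(\la)}\,\PP_{\la\mu}(a,z)$ with constants $C_{\la\mu}$. The positions of the poles in $a$ do not depend on $z$.
\item[(c)] For generic small $z$, the function $\sum_\mu\PP_{\la\mu}\Vh_\mu$ has no poles in a punctured neighborhood of $a=0$.
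\end{itemize}
The mirror symmetry conjecture identifies the function in (c) with the dual vertex function.

\begin{thm}\label{analytic}
For any partition $\la$ of $n$, and for small nonzero $a,z$, we have the equality of meromorphic functions
$$
\Vh_\la(z,a;q/t)=\sum_{|\mu|=n}\PP_{\la\mu}(a,z)\,\Vh_\mu(a,z;t).
$$
\end{thm}
\begin{proof}
Denote the right hand side by $\mathcal V$. Its possible poles in $a$ lie in a discrete subset of $\C^\times$ independent of $z$. So the neighborhood in (c) can be chosen independent of $z$. Choose a generic small $r>0$, and let $\Gamma$ be the union of the circles $|a|=r|q|^N$, $N\geq0$.

The coefficient $W(d)$ is a product of $O(|d|)$ factors $((1-tv)/(1-qv))^{\pm1}$. Here $v$ is a power of $q$ times one of finitely many monomials in $a,t$. These factors are uniformly bounded on $\Gamma$. Hence $|W(d)|\leq C^{|d|}$ on $\Gamma$, and all $\Vh_\mu$ are bounded on $\Gamma$ for small $z$.

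Fix $M\geq1$. The function $W(d)$ has no poles in the disc $|a|\leq r|q|^{|d|}$. By the Cauchy estimates, on $\Gamma$ it differs from its Taylor polynomial of degree $M-1$ by at most $C_MC^{|d|}|q|^{-M|d|}|a|^M$. Let $|z|$ be small enough, depending on $M$. Then on $\Gamma$
$$
\Vh_\la=\sum_{k<M}v_k(z)\,a^k+O(a^M),
$$
where $v_k(z)$ is the coefficient of $a^k$ in the power series \eqref{Vhat}. By (a) and (b), we also have $\PP_{\la\mu}=O(a^M)$ on $\Gamma$ for $\mu\neq\la$ and generic small $z$.

By (c) and the maximum principle, for such $z$ the function $\mathcal V$ is holomorphic at $a=0$, and its first $M$ Taylor coefficients are $v_k(z)$. By Theorem \ref{main}, these are the first $M$ coefficients of $\Vh_\la^!$. The Laurent coefficients of $\mathcal V$ in $a$ are meromorphic in $z$, and so are the coefficients of $\Vh_\la^!$. Hence the equality of coefficients extends to a range of $z$ independent of $M$. Since $M$ is arbitrary, $\mathcal V=\Vh_\la^!$.
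\end{proof}

\begin{remark}
The first statement of Theorem \ref{main} also describes mirror symmetry with descendants. For a symmetric Laurent polynomial $f$, the series $V_\la\Psi(f(X),1)$ is the vertex function with the descendant $f$. On the mirror side this insertion becomes the Macdonald operator $f(Y^!)$ applied to the kernel $K^!$.
\end{remark}

\end{document}
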